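\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Epstein zeta functions without positive zeros in all large dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every sufficiently large dimension there is a lattice whose Epstein zeta function has no zero on the positive real axis. This answers a question of Sarnak and Str\"ombergsson. Although such lattices are rare, most lattices are very close to one. The proof bounds the eigenvalues of the Hessian of lattice energies at a random lattice and then performs a single gradient step.
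\end{abstract}

\maketitle

\section{Introduction}

Let $L\subseteq\R^n$ be a lattice of covolume $1$. Its Epstein zeta function
\[
E(L,s)=\sum_{x\in L\setminus\{0\}}|x|^{-2s},\qquad \Re s>n/2,
\]
is the potential energy of $L$ for an inverse power law. It extends meromorphically to the plane, with one simple pole at $s=n/2$ and with $E(L,0)=-1$. So it has no zero in $(0,\infty)$ exactly when it is negative on $(0,n/2)$.

Sarnak and Str\"ombergsson \cite{SS} studied lattices which minimize $E(\cdot,s)$ for all $s>0$ at once. They observed that such a lattice must satisfy $E(L,s)<0$ on $(0,n/2)$. The $E_8$ lattice and the Leech lattice are such minimizers, by Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV}. Sarnak and Str\"ombergsson asked whether, in high dimensions, there is any lattice at all whose zeta function has no zero in $(0,\infty)$.

The closest earlier work is by S\"odergren \cite{So}, who studied this question for random lattices. He found the limit distribution of the normalized zeta function on $[(\frac14+\varepsilon)n,(\frac12-\varepsilon)n]$, and he showed that the probability of having no zero in $(0,\infty)$ tends to $0$. Later Str\"ombergsson and S\"odergren obtained limit theorems for the number of lattice points in balls of subexponential volume \cite{StSo1}, and for the short vectors of a lattice together with those of its dual \cite{StSo2}. To our knowledge the existence question has remained open. The difficulty lies near $s=n/4$, where exponentially many vectors of $L$ and of the dual lattice $L^*$ contribute.

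\subsection{Structure of the paper and main results}

\subsubsection{Existence}
We answer the question affirmatively.

\begin{theorem}\label{thm:exist}
For every sufficiently large $n$ there is a lattice $L\subseteq\R^n$ with $E(L,s)<0$ for all $0<s<n/2$. In particular, $E(L,s)$ has no zero in $(0,\infty)$.
\end{theorem}

So the necessary condition of Sarnak and Str\"ombergsson excludes universal minimizers in no large dimension. We do not compute how large $n$ has to be.

\subsubsection{Random lattices}
A random lattice is one drawn from the invariant probability measure on $\mathrm{SL}_n(\R)/\mathrm{SL}_n(\Z)$. We write $\|\cdot\|$ for the Frobenius norm. Theorem~\ref{thm:exist} follows from a more precise statement.

\begin{theorem}\label{thm:main}
Let $L\subseteq\R^n$ be a random lattice. With probability tending to $1$ as $n\to\infty$, there is a traceless symmetric matrix $B$ with $\|B\|\le(\log n)^{0.95}$ such that
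\[
E(e^{B/n}L,s)<0\qquad\text{for all }0<s<n/2.
\]
\end{theorem}

\subsubsection{Proof techniques}
Our starting point is the local analysis of Heimendahl, Marafioti, Thiemeyer, Vallentin and Zimmermann \cite{HMTVZ}, which builds on \cite{SS,CS}. There the gradient of an energy is the failure of the shells to be spherical $2$-designs, and the Hessian is controlled through the eigenvalues of the form $H\mapsto\sum_x(x^{\sf T}Hx)^2$, summed over a shell. We study the same two objects at a random lattice. The gradient turns out to be large, while all eigenvalues of the Hessian are small in comparison. So the energy is almost linear on a ball which is large enough to change its sign.

Two further ideas are borrowed. Deforming a random lattice to push its short vectors outwards goes back to Rogers \cite{Ro47} and is central in the work of Klartag \cite{Kl}. Bounding the variance of an inner product of gradients by operator norms of Hessians is the idea behind Chatterjee's second order Poincar\'e inequalities \cite{Ch}.

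Section~\ref{sec:tool} collects the tools, and Section~\ref{sec:strategy} defines $B$. Section~\ref{sec:eig} contains the eigenvalue bounds. In Section~\ref{sec:step} we analyze the gradient step and prove Theorem~\ref{thm:main}.

\section{Toolbox}\label{sec:tool}

\subsection{Notation}
Throughout, $L$ is a random lattice, $n$ is large and $m=n/2$. The dual $L^*$ has the same distribution as $L$. We fix $b\ge1$, and the constants $C,c>0$ depend only on $b$. We write whp for ``with probability tending to $1$''. The notation $X\preceq Y$ means that for each fixed $\delta>0$ we have whp $X\le n^\delta Y$, simultaneously for all values of the parameters involved. For matrices we put $H[x]=x^{\sf T}Hx$ and $\langle A,H\rangle=\Tr(A^{\sf T}H)$.

For $x\in\R^n\setminus\{0\}$ let
\[
\hat x=x/|x|,\qquad u=\pi|x|^2,\qquad V=u^m/\Gamma(m+1),\qquad \ell=\log V.
\]
Thus $V$ is the volume of the ball of radius $|x|$, and $\int f=\int_0^\infty f\,dV$ for radial $f$. Let $\ell^*$ be the value of $\ell$ at $u=m/2$. By Stirling's formula,
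\begin{equation}\label{eq:lstar}
e^{\ell^*}\sim(e/2)^m/\sqrt{2\pi m},\qquad \ell^*/m\to\log(e/2)=0.306\ldots
\end{equation}
For $s$ in the interval $J=[m/2-\sqrt n,\,m]$ we write
\[
a=s/m,\qquad \eta=s-m/2,\qquad
\sigma(s)=\begin{cases}\sqrt{n/(1+\eta)}&\text{if }\eta\ge0,\\ \sqrt n\,e^{|\eta|/2}&\text{if }\eta<0.\end{cases}
\]
Note that $\sigma\ge1$. Put $\gamma(s)=\Gamma(s)\Gamma(m+1)^{-s/m}$, so that $\Gamma(s)u^{-s}=\gamma(s)V^{-a}$. Stirling's formula gives
\begin{equation}\label{eq:gamma}
\gamma(m/2)\ge2^{-m/2}/n,\qquad 0.3\le(\log\gamma)'(s)\le1.1,
\end{equation}
the latter for all $s$ within distance $1$ of $J$.

A bounded radial function $f$ is \emph{admissible} if it is supported in $-b\le\ell\le\ell^*+1$. We use the norms
\[
N(f)=\|f\|_2+\sup V^{1/2}|f|,\qquad N_1(f)=N(f)+N(f'),
\]
where $f'=\partial f/\partial\ell$. If $f=V^{-1/2}w(\ell)$, then $\|f\|_2^2=\int w^2\,d\ell$.

\subsection{Mean value formulas}
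For a scalar or vector valued integrable function $f$ we define the centered sum
\[
S_Lf=\sum_{x\in L\setminus\{0\}}f(x)-\int_{\R^n}f.
\]
The formula of Siegel \cite{Si} and Rogers \cite{Ro55} states that for $k<n$ and measurable $F\ge0$,
\[
\E\sum_{x_1,\dots,x_k\in L}F(x_1,\dots,x_k)=\sum_W\int_{\R^{n\times\dim W}}F(YM_W)\,dY.
\]
Here $W$ runs over all subspaces of $\Q^k$, and the rows of $M_W$ form a basis of $W\cap\Z^k$. Call $W$ \emph{proper} if it contains no coordinate axis and lies in no coordinate hyperplane. Omitting zero vectors removes the $W$ inside a coordinate hyperplane. If $W$ contains the $i$-th axis, then its term for $F=f_1\otimes\dots\otimes f_k$ splits off the factor $\int f_i$. So inclusion and exclusion give
\begin{equation}\label{eq:rogers}
\E\prod_{i=1}^kS_Lf_i=\sum_{W\text{ proper}}\int(f_1\otimes\dots\otimes f_k)(YM_W)\,dY.
\end{equation}

\begin{lemma}\label{lem:two}
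Let $f,g\in L^1\cap L^2$ be even functions with values in a Euclidean space. Then
\[
\E\langle S_Lf,S_Lg\rangle=2\int\langle f,g\rangle+O(2^{-m}\|f\|_2\|g\|_2).
\]
The same formula holds for $\E\langle S_Lf,S_{L^*}g\rangle$, with the Fourier transform $\mathcal Fg$ in place of $g$ on the right.
\end{lemma}

\begin{proof}
For $k=2$ the proper subspaces are the lines through primitive vectors $(p,q)$ with $pq\neq0$. Such a line contributes $\int\langle f(px),g(qx)\rangle\,dx$, which is at most $|pq|^{-m}\|f\|_2\|g\|_2$ in absolute value. This gives the first formula. For Schwartz functions, Poisson summation gives $S_{L^*}g=S_L\mathcal Fg$. The second formula follows by density.
\end{proof}

\subsection{A Poincar\'e inequality}
For a smooth function $\Phi$ on the space of lattices, let $\nabla\Phi(L)$ be the traceless symmetric matrix with $\langle\nabla\Phi(L),H\rangle=\frac d{dt}\Phi(e^{tH}L)|_{t=0}$ for all traceless symmetric $H$.

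\begin{lemma}\label{lem:poincare}
If $\Phi\in L^2$ is smooth and rotation invariant, then $\Var\Phi\le Cn^{-2}\,\E\|\nabla\Phi\|^2$.
\end{lemma}

\begin{proof}
Let $H_0=\mathrm{diag}(1,0,\dots,0,-1)$. We use the following quantitative form of property (T), a special case of \cite[Theorem 1.1]{Oh}. There is an absolute constant $\xi<1$ such that, for $n\ge3$, every $\mathrm{SO}(n)$-invariant vector $v$ in a unitary representation of $\mathrm{SL}_n(\R)$ without nonzero invariant vectors satisfies $|\langle e^{H_0}v,v\rangle|\le\xi\|v\|^2$. For $v=\Phi-\E\Phi$ this gives
\[
2(1-\xi)\Var\Phi\le\E\big(\Phi(e^{H_0}L)-\Phi(L)\big)^2\le\E\langle\nabla\Phi,H_0\rangle^2.
\]
The quadratic form $H\mapsto\E\langle\nabla\Phi,H\rangle^2$ is rotation invariant, and the traceless symmetric matrices form an irreducible representation of dimension $d=n(n+1)/2-1$. So the right hand side equals $(2/d)\,\E\|\nabla\Phi\|^2$.
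\end{proof}

\subsection{Suprema over $s$}

\begin{lemma}\label{lem:sup}
Let $f_s=V^{-a}\beta_s$ for $s\in J$, where $\beta_s$ is admissible and smooth in $s$, with $|\beta_s|\le C$ and $|\partial_s\beta_s|\le C/n$. Let $\Lambda$ be a random continuous seminorm such that $\|\Lambda(f)\|_{L^p}\le\kappa N(f)$ for $f=f_s$ and $f=\partial_sf_s$. Then $N(f_s)\le C\sigma(s)$ and
\[
\Big\|\sup_{s\in J}\Lambda(f_s)/\sigma(s)\Big\|_{L^p}\le C\kappa(\log n)^{1/p}.
\]
The logarithm can be omitted if the supremum is restricted to $\eta\ge m/10$. If $\beta_s=\beta$ is independent of $s$ and $|\beta'|\le C$, then $N$ can be replaced by $N_1$ throughout.
\end{lemma}

\begin{proof}
We have $V^{-a}=V^{-1/2}e^{-\eta\ell/m}$, and $-b\le\ell\le0.31m$ on the support. For $\eta\ge0$, direct integration gives $N(f_s)\le C\sigma$ and $N(\partial_sf_s)\le C\sigma/(1+\eta)$. For $\eta<0$ both norms are at most $C\sqrt n\,e^{0.31|\eta|}=C\sigma e^{-0.19|\eta|}$. Under the last hypothesis the same bounds hold for $N_1$.

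Split $J$ into the interval $\eta\le0$ and the $O(\log n)$ intervals $2^j\le1+\eta\le2^{j+1}$. On each of them,
\[
\sup\frac{\Lambda(f_s)}\sigma\le\frac{\Lambda(f_{s_0})}{\sigma(s_0)}+\int\Big(\frac{\Lambda(\partial_sf_s)}\sigma+\frac{|\partial_s\sigma|}{\sigma^2}\Lambda(f_s)\Big)ds,
\]
where $s_0$ is an endpoint. By Minkowski's inequality the right hand side has $L^p$-norm at most $C\kappa$. Now add the $p$-th powers. Only $O(1)$ of the intervals meet $\eta\ge m/10$.
\end{proof}

\section{Strategy}\label{sec:strategy}

Put $g_s(u)=\int_1^\infty t^{s-1}e^{-tu}\,dt$. Its integral over $\R^n$ is $1/(m-s)$ when $s<m$. So Riemann's formula for the analytic continuation reads
\begin{equation}\label{eq:riemann}
\pi^{-s}\Gamma(s)E(L,s)=S_Lg_s+S_{L^*}g_{m-s},\qquad0<s<m.
\end{equation}
Let $H$ be symmetric with $I+H$ positive definite of determinant $1$. Replacing $L$ by $(I+H)^{1/2}L$ turns $S_Lg_s$ into $S_Lg_s^H$, where $g_s^H(x)=g_s\big(u(1+H[\hat x])\big)$. We consider matrices with $\|H\|\le\rho$, where
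\[
R=(\log n)^{0.95},\qquad\rho=2R/m.
\]
This radius is chosen so that $(1-2\rho)^{-m}=n^{o(1)}$.

We sort the lattice vectors by their lengths \emph{before} the deformation. Fix a smooth decreasing function $\chi$ which equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Let $\theta$ be the indicator function of $\ell\ge-b$. With $\ell_1=\frac1{20}\log n$ put
\[
\chi_0=\theta\,\chi(\ell-\ell_1),\qquad\chi_1=\big(1-\chi(\ell-\ell_1)\big)\chi(\ell-\ell^*).
\]
The first step replaces $g_s$ by a truncated power. Define
\[
M_H(L,s)=S_L\big((\chi_0+\chi_1)V^{-a}(1+H[\hat x])^{-s}\big).
\]

\begin{lemma}\label{lem:trunc}
Whp the following hold for all symmetric $H$ with $\|H\|\le\rho$.
\begin{enumerate}
\item[(i)] $|S_L(\theta g_s^H)/\gamma(s)-M_H(L,s)|\le n^{-1/5}\sigma(s)$ for all $s\in J$.
\item[(ii)] $|S_L(\theta g_s^H)|\le n2^{-m/2}$ for all $0<s\le m/2-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
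For a bounded radial function $\psi$ let
\[
D(\psi,t)=\sup_{\|H\|\le\rho}\big|S_L\big(\psi e^{-tu(1+H[\hat x])}\big)\big|.
\]
Expand in powers of $H$. The $k$-th term is bounded by the norm of the tensor $S_L\big(\psi e^{-tu}\frac{(t\rho u)^k}{k!}\hat x^{\otimes2k}\big)$. Since $(t\rho u)^k/k!\le2^{-k}e^{2t\rho u}$, Lemma~\ref{lem:two} gives
\begin{equation}\label{eq:D}
\E D(\psi,t)\le C\|\psi e^{-(1-2\rho)tu}\|_2.
\end{equation}
Recall that $\|e^{-tu}\|_2=(2t)^{-m/2}$. The quantity in (ii) is at most $\int_1^\infty t^{m/2-2}D(\theta,t)\,dt$, which has mean at most $n^{o(1)}2^{-m/2}$. This proves (ii).

For (i), put $\psi_t=\chi_0+\chi_1$ for $t<1$ and $\psi_t=\theta-\chi_0-\chi_1$ for $t\ge1$. From $\int_0^\infty t^{s-1}e^{-tu}dt=\gamma(s)V^{-a}$ we get
\[
|S_L(\theta g_s^H)-\gamma(s)M_H(L,s)|\le K(s),\qquad K(s)=\int_0^\infty t^{s-1}D(\psi_t,t)\,dt.
\]
On the support of $\psi_t$ we have $(1-t)u\le(1-t)m/2+1$. So \eqref{eq:D} gives
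\[
\E D(\psi_t,t)\le C(2-4\rho)^{-m/2}e^{(1-t)(1-2\rho)m/2}.
\]
We integrate and use $(m/2)^{-s}\Gamma(s)=\gamma(s)e^{-a\ell^*}$ together with \eqref{eq:lstar}. For $s\in J$ this yields
\[
\E K(s)\le n^{o(1)}(e/2)^{m/2}\gamma(s)e^{-a\ell^*}\le n^{-1/4+o(1)}e^{-|\eta|/10}\gamma(s)\sigma(s).
\]
Cover $J$ by intervals $[s_j,s_{j+1}]\subseteq J$ of length between $1/2$ and $1$. On each of them $K(s)\le K(s_j)+K(s_{j+1})$, and $\gamma\sigma$ varies by a bounded factor, by \eqref{eq:gamma}. Summing over $j$ shows that $\sup_JK/(\gamma\sigma)$ has mean at most $n^{-1/4+o(1)}$. Markov's inequality finishes the proof.
\end{proof}

In the expansion of $M_H$ in powers of $H$, the linear and the quadratic term are multiples of sums $S_L(fH[\hat x])$ and $S_L(fH[\hat x]^2)$. For traceless $H$ the first sum equals $\langle A_f(L),H\rangle$, where
\[
A_f(L)=\sum_{x\in L\setminus\{0\}}f(x)\big(\hat x\hat x^{\sf T}-I/n\big).
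\]
This matrix plays the role of the gradient. It vanishes if all shells of $L$ are spherical $2$-designs. We move along such a gradient for $L$ and for $L^*$ at the same time. Put
\begin{gather*}
\lambda=(\log n)^{0.4},\qquad\phi=\lambda\,\theta\,V^{-1/2}(1+\ell^2)^{-1/4}\chi(\ell-n/100),\\
B=\tfrac12\big(A_\phi(L)-A_\phi(L^*)\big).
\end{gather*}
Then $N_1(\phi\chi_1)$ and $N(\phi)$ are $O((\log n)^{0.9})$. By Lemma~\ref{lem:two}, $\|B\|\le R$ whp. Exchanging $L$ and $L^*$ changes the sign of $B$, and $(e^{B/n}L)^*=e^{-B/n}L^*$, so the construction is symmetric.

The following proposition is the main estimate. It says that the step acts as if it increased the value of $\ell$ at each lattice vector by $\phi$, and did nothing else.

\begin{proposition}\label{prop:step}
Let $H=e^{B/m}-I$. Whp we have, for all $s\in J$,
\[
M_H(L,s)\le S_Lh_s-\Delta(s)+n^{-1/100}\sigma(s),
\]
where
\[
h_s=V^{-a}(\chi_0e^{-a\phi}+\chi_1),\qquad
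\Delta(s)=\int V^{-a}\big(\chi_0(1-e^{-a\phi})+a\chi_1^2\phi\big).
\]
\end{proposition}

\section{Eigenvalues of the Hessian}\label{sec:eig}

\subsection{Fourth moments}
For admissible $f$ and $i,j\ge1$ with $i+j$ even, consider the $n^i\times n^j$ matrix
\[
T_{i,j}(f)=S_L\big(f\,\hat x^{\otimes i}(\hat x^{\otimes j})^{\sf T}\big).
\]
For example, $T_{2,2}(f)$ represents the form $H\mapsto S_L(fH[\hat x]^2)$. In general,
\begin{equation}\label{eq:flatten}
|S_L(fH[\hat x]^k)|\le\|T_{2,2k-2}(f)\|_\op\|H\|^k\qquad(k\ge2).
\end{equation}

\begin{proposition}\label{prop:four}
Let $f$ be admissible and supported in $V\ge v$. Then, uniformly in $i$ and $j$,
\[
\E|S_Lf|^4+\E\|T_{1,1}(f)\|^4\le CN(f)^4,\qquad
\E\|T_{i,j}(f)\|_\op^4\le C\Big(\frac1n+\frac1v\Big)N(f)^4.
\]
\end{proposition}

\begin{proof}
Let $T=T_{i,j}(f)$. We bound $\|T\|_\op^4$ by $\Tr(TT^{\sf T})^2$. Apply \eqref{eq:rogers} with $k=4$ to the matrix entries and sum. Each of the three expectations becomes a sum over proper $W\subseteq\Q^4$ of integrals of $\kappa\prod_{\nu=1}^4f(x_\nu)$, where $|\kappa|\le1$. For the trace,
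\[
\kappa=(\hat x_1\cdot\hat x_2)^j(\hat x_2\cdot\hat x_3)^i(\hat x_3\cdot\hat x_4)^j(\hat x_4\cdot\hat x_1)^i.
\]

There are $8$ lines $x_1=\pm x_2=\pm x_3=\pm x_4$. Each contributes at most $\int f^4\le N(f)^4/v$, and we may assume $v\ge e^{-b}$. There are $12$ planes which pair the four vectors up to sign. Each contributes at most $\|f\|_2^4$. For the trace this improves to $\|f\|_2^4/n$, because $|\kappa|$ is then at most the squared inner product of two independent unit vectors.

It remains to show that all other $W$ contribute $O(0.9^m)N(f)^4$ in total. On the support of $f$ the ratio $\varrho=2u/m$ lies in $[2/e-o(1),1+o(1)]$. Let $t=1.15$. Then $t\varrho-1-\log(t\varrho)\le0.0135$ there. Since $V=e^{o(n)}(e\varrho/2)^m$, we obtain
\[
|f|\le N(f)\,e^{0.007m}(2t)^{m/2}e^{-tu}.
\]
Let $r=\dim W$ and $d(W)=\det(M_WM_W^{\sf T})$. Evaluating the Gaussian integral bounds the contribution of $W$ by $N(f)^4q(W)^m$, where
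\[
q(W)=4e^{0.028}\,t^{2-r}/d(W).
\]
The number $d(W)$ is the sum of the squares of the Pl\"ucker coordinates of $M_W$. We go through the cases.
\begin{itemize}
\item If $r=1$ and $W$ is not one of the $8$ lines, then $d(W)\ge7$ and $q(W)<0.68$.
\item If $r=2$, properness means that $M_W$ has no zero column and no three parallel columns. So at least four Pl\"ucker coordinates are nonzero, and $d(W)=4$ only for the $12$ planes. Otherwise $d(W)\ge5$ and $q(W)<0.83$.
\item If $r=3$, the normal vector of $W$ has four nonzero entries. So $d(W)\ge4$ and $q(W)<0.9$.
\end{itemize}
Finally $\sum_Wq(W)^4$ converges, because Pl\"ucker vectors lie in $\Z^4$ or $\Z^6$. So the sum of $q(W)^m$ over the remaining $W$ is $O(0.9^m)$.
\end{proof}

\subsection{Inner products of gradients}

\begin{lemma}\label{lem:mean}
Let $f,g$ be admissible, with $g$ supported in $\ell\le n/100+1$. Then, up to errors $O(e^{-cn}\|f\|_2\|g\|_2)$,
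\[
\E\langle A_f(L),A_g(L)\rangle=2\Big(1-\frac1n\Big)\int fg,\qquad\E\langle A_f(L),A_g(L^*)\rangle=0.
\]
\end{lemma}

\begin{proof}
Let $P=\hat x\hat x^{\sf T}-I/n$. Then $A_f(L)=S_L(fP)$ and $\|P\|^2=1-1/n$, so the first formula follows from Lemma~\ref{lem:two}.

For the second we must bound $\int\langle fP,\mathcal F(gP)\rangle$. The entries of $P$ are spherical harmonics of degree $2$. By Bochner's formula \cite[Theorem IV.3.10]{SW}, $\mathcal F$ acts on the radial parts as an operator unitarily equivalent, through multiplication by $r^{(n-1)/2}$, to the one on $L^2(dr)$ with kernel $-2\pi\sqrt{rr'}J_{m+1}(2\pi rr')$. On the supports of $f$ and $g$ we have $2u/m\le1+o(1)$ and $2u/m\le0.76$, respectively. Hence $2\pi rr'\le0.9m$. For $0<z\le1$ one has \cite[10.14.5]{DLMF}
\[
|J_\nu(\nu z)|\le\bigg(\frac{z\,e^{\sqrt{1-z^2}}}{1+\sqrt{1-z^2}}\bigg)^{\nu},
\]
and the base increases with $z$ to the value $1$ at $z=1$. So the kernel is $O(e^{-cn})$ on these supports, and the claim follows from the Cauchy--Schwarz inequality.
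\end{proof}

The next lemma avoids any computation of joint fourth moments of $L$ and $L^*$.

\begin{lemma}\label{lem:var}
Let $f,g$ be smooth, admissible and supported in $\ell\ge\ell_1$. Let $L'$ be $L$ or $L^*$. Then $\Phi=\langle A_f(L),A_g(L')\rangle$ has standard deviation at most $Cn^{-1/80}N_1(f)N_1(g)$.
\end{lemma}

\begin{proof}
Let $G$ and $H$ be traceless and symmetric. The derivative of $f(x)G[\hat x]$ along the flow $x\mapsto e^{tH}x$ is
\[
(nf'-2f)\,H[\hat x]\,G[\hat x]+f\cdot(HG+GH)[\hat x].
\]
Its integral is zero, because the flow preserves volume. So the derivative of $\langle A_f(L),G\rangle$ in the direction $H$ is at most
\[
\big(\|T_{2,2}(nf'-2f)\|_\op+2\|T_{1,1}(f)\|\big)\|H\|\|G\|
\]
in absolute value. By Proposition~\ref{prop:four} with $v=n^{1/20}$, the bracket has $L^4$-norm at most $Cn^{1-1/80}N_1(f)$. The same argument applies to $A_g(L')$, where $L^*$ moves by $e^{-tH}$. Moreover $A_f$ is the traceless part of $T_{1,1}(f)$, so $\|A_f\|$ has $L^4$-norm at most $CN(f)$, and likewise for $g$. The product rule and the Cauchy--Schwarz inequality give
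\[
(\E\|\nabla\Phi\|^2)^{1/2}\le Cn^{1-1/80}N_1(f)N_1(g).
\]
Now apply Lemma~\ref{lem:poincare}.
\end{proof}

\subsection{Short vectors}
Call a vector of $L$ or of $L^*$ \emph{short} if $-b\le\ell\le\ell_1+1$. We treat the two lattices as disjoint sets. By the mean value formula,
\begin{equation}\label{eq:short}
\sum_{z\text{ short}}V(z)^{-1/2}\preceq n^{1/40}.
\end{equation}
From now on let $f_s=\chi_1V^{-a}$.

\begin{lemma}\label{lem:short}
For short $z$ let $\delta_z=1$ if $z\in L$ and $\delta_z=0$ if $z\in L^*$. For all short $z$ and all $s\in J$,
\[
\big|A_\phi(L)[\hat z]-2\delta_z\phi(z)\big|\preceq n^{-1/20},\qquad
\big|A_{f_s}(L)[\hat z]-2\delta_zf_s(z)\big|\preceq n^{-1/20}\sigma(s).
\]
\end{lemma}

\begin{proof}
Let $\iota$ be the indicator function of $e^{-b}\le V\le n^{1/5}$, and let $Z$ be the set of vectors of $L$ and $L^*$ in this range. Call $(z,z')\in Z^2$ trivial if both lie in the same lattice and $z'=\pm z$. Put
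\[
Y=\sum_{(z,z')\text{ nontrivial}}\big((\hat z\cdot\hat z')^2+1/n\big).
\]
Apply Lemma~\ref{lem:mean} with $f=g=\iota$. Its main term is exactly the mean contribution of the trivial pairs. So the sum of $(\hat z\cdot\hat z')^2-1/n$ over the nontrivial pairs has exponentially small mean. Also $\E|Z|^2=O(n^{2/5})$ by Lemma~\ref{lem:two}. Hence $\E Y=O(n^{-3/5})$, and whp $Y\le n^{-1/2}$.

On this event every admissible $f$ satisfies, for all short $z$,
\[
\big|A_f(L)[\hat z]-2\delta_zf(z)\big|\le Cn^{-1/2}N(f)+2\big\|T_{1,1}\big((1-\iota)f\big)\big\|_\op.
\]
By Proposition~\ref{prop:four} with $v=n^{1/5}$, the last term has $L^4$-norm at most $Cn^{-1/20}N(f)$. This proves the claim for $\phi$, and Lemma~\ref{lem:sup} gives the claim for $f_s$.
\end{proof}

\section{The gradient step}\label{sec:step}

\subsection{Proof of Proposition~\ref{prop:step}}
We may assume $\|B\|\le R$. Then $\|H\|\le\rho$ and $\|sH-aB\|\le CR^2/n$. We treat the parts of $M_H$ with weights $\chi_0$ and $\chi_1$ separately.

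\subsubsection{Short vectors}
Apply Lemma~\ref{lem:short} to $L$ and to $L^*$. It gives $|B[\hat x]-\phi(x)|\preceq n^{-1/20}$ for short $x\in L$. Hence
\[
(1+H[\hat x])^{-s}\le e^{-a\phi(x)}+\varepsilon,\qquad\text{where }\varepsilon\preceq n^{-1/20}.
\]
By Jensen's inequality, the mean of $(1+H[\hat x])^{-s}$ over the unit sphere is at least $(1+\Tr H/n)^{-s}\ge1-CR^2/n^2$. On the support of $\chi_0$ we have $V^{-a}\le CV^{-1/2}$. With \eqref{eq:short} we obtain
\begin{equation}\label{eq:part0}
S_L\big(\chi_0V^{-a}(1+H[\hat x])^{-s}\big)\le S_L(\chi_0V^{-a}e^{-a\phi})-\int\chi_0V^{-a}(1-e^{-a\phi})+\varepsilon_0,
\end{equation}
where $\varepsilon_0\preceq n^{-1/40}$.

\subsubsection{Long vectors}
The binomial series gives
\[
S_L\big(f_s(1+H[\hat x])^{-s}\big)=S_Lf_s-s\langle T_{1,1}(f_s),H\rangle+\sum_{k\ge2}\binom{-s}kS_L(f_sH[\hat x]^k).
\]
By \eqref{eq:flatten}, the last sum divided by $\sigma(s)$ is at most
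\[
\sum_{k\ge2}\binom{m+k-1}k\rho^k\sup_{s\in J}\frac{\|T_{2,2k-2}(f_s)\|_\op}{\sigma(s)}
\]
in absolute value. This bound does not involve $H$, so it is irrelevant that $H$ depends on $L$. By Proposition~\ref{prop:four} and Lemma~\ref{lem:sup}, its mean is at most
\[
C(1-\rho)^{-m}n^{-1/80}\log n=n^{-1/80+o(1)}.
\]
The same two results give $\|T_{1,1}(f_s)\|\preceq\sigma(s)$. Since $B$ is traceless, the linear term equals $-a\langle A_{f_s}(L),B\rangle$ up to an error $\preceq\sigma(s)/n$.

Write $B=B_0+B_1$ according to $\phi=\chi_0\phi+\chi_1\phi$. Lemma~\ref{lem:mean}, Lemma~\ref{lem:var} and Lemma~\ref{lem:sup} with $p=2$ and the norm $N_1$ show that
\[
\Big|\langle A_{f_s}(L),B_1\rangle-\int f_s\chi_1\phi\Big|\preceq n^{-1/80}\sigma(s).
\]
Furthermore,
\[
\langle A_{f_s}(L),B_0\rangle=\frac12\sum_{z\text{ short}}(2\delta_z-1)\,\chi_0(z)\phi(z)\,A_{f_s}(L)[\hat z].
\]
By Lemma~\ref{lem:short} and \eqref{eq:short}, this equals the nonnegative number $\sum_z\delta_z\chi_0(z)\phi(z)f_s(z)$ up to an error $\preceq n^{-1/40}\sigma(s)$. Altogether,
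\begin{equation}\label{eq:part1}
S_L\big(f_s(1+H[\hat x])^{-s}\big)\le S_Lf_s-a\int\chi_1^2V^{-a}\phi+\varepsilon_1,
\end{equation}
where $\varepsilon_1\preceq n^{-1/80}\sigma(s)$. Adding \eqref{eq:part0} and \eqref{eq:part1} proves the proposition. \qed

\subsection{The gain exceeds the fluctuations}

\begin{lemma}\label{lem:gain}
We have $\Delta\ge0$ on $J$, and
\[
\Delta(s)\ge(\log n)^{0.3}\sigma(s)\quad\text{if }0\le\eta\le m/10,\qquad
\Delta(s)\ge c\log\lambda\quad\text{if }\eta\ge m/10.
\]
Whp we have $|S_Lh_s|\le(\log n)^{0.26}\sigma(s)$ for all $s\in J$, and $|S_Lh_s|\le\sqrt{\log\lambda}$ whenever $\eta\ge m/10$.
\end{lemma}

\begin{proof}
On the support of $\phi$ we have $\chi_0+\chi_1=1$, and so $\chi_0+\chi_1^2\ge3/4$. Hence
\[
\Delta(s)\ge c\int V^{-a}\min(1,\phi).
\]
For $1\le V\le\lambda$ we have $\phi\ge1$. This gives $\Delta(s)\ge c\log\lambda$ for all $s\in J$.

Now let $0\le\eta\le m/10$ and $\ell_0=2\log\lambda$. On the interval $\ell_0\le\ell\le\ell_0+\sigma^2/200$, which lies below $n/100$, we have
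\[
\phi\le1,\qquad e^{-\eta\ell/m}\ge c\lambda^{-0.2},\qquad(1+\ell^2)^{-1/4}\ge c/(\sigma\sqrt{\ell_0}).
\]
There $V^{-a}\phi\,dV=\lambda e^{-\eta\ell/m}(1+\ell^2)^{-1/4}\,d\ell$. Therefore
\[
\Delta(s)\ge c\lambda^{0.8}\sigma/\sqrt{\ell_0}=(\log n)^{0.32-o(1)}\sigma.
\]

The function $\beta_s=\chi_0e^{-a\phi}+\chi_1$ satisfies the hypotheses of Lemma~\ref{lem:sup}, since $\phi e^{-a\phi}\le C$. Apply that lemma with $p=4$ and $\Lambda(f)=|S_Lf|$, using Proposition~\ref{prop:four}. As $\sigma\le C$ for $\eta\ge m/10$, both bounds on $S_Lh_s$ follow from Markov's inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The expected number of pairs $\pm x\in L\setminus\{0\}$ with $\ell<-b$ is $e^{-b}/2$, and the same holds for $L^*$. So with probability at least $1-e^{-b}-o(1)$ the following are all true: neither lattice has such a vector, $\|B\|\le R$, and the conclusions of Lemma~\ref{lem:trunc}, Proposition~\ref{prop:step} and Lemma~\ref{lem:gain} hold for both $L$ and $L^*$. Fix such a lattice, and put $H=e^{B/m}-I$ and $H^*=e^{-B/m}-I$.

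Let $m/2\le s<m$. The region $\ell<-b$ contains no nonzero vector of either lattice, so it contributes negatively to the centered sums in \eqref{eq:riemann}. Hence
\begin{equation}\label{eq:final}
\frac{\pi^{-s}\Gamma(s)}{\gamma(s)}E(e^{B/n}L,s)\le\frac{S_L(\theta g_s^H)}{\gamma(s)}+\frac{S_{L^*}(\theta g_{m-s}^{H^*})}{\gamma(s)}.
\end{equation}
By Lemma~\ref{lem:trunc}(i) and Proposition~\ref{prop:step}, the first term on the right is at most
\[
S_Lh_s-\Delta(s)+2n^{-1/100}\sigma(s).
\]

For the second term there are two cases. If $\eta\le\sqrt n$, then $m-s\in J$, and the same bound applies to $L^*$ at $m-s$. By Lemma~\ref{lem:gain} and \eqref{eq:gamma}, the term is at most
\[
2(\log n)^{0.26}\,\frac{\gamma(m-s)}{\gamma(s)}\,\sigma(m-s)\le2(\log n)^{0.26}\sqrt n\,e^{-\eta/10}\le C(\log n)^{0.26}\sigma(s).
\]
If $\eta>\sqrt n$, then Lemma~\ref{lem:trunc}(ii) and \eqref{eq:gamma} bound it by $n^2e^{-0.3\sqrt n}$.

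By Lemma~\ref{lem:gain}, the right hand side of \eqref{eq:final} is therefore at most
\[
\begin{cases}
\big(C(\log n)^{0.26}-(\log n)^{0.3}\big)\sigma(s)&\text{if }0\le\eta\le m/10,\\
\sqrt{\log\lambda}-c\log\lambda+o(1)&\text{if }\eta\ge m/10.
\end{cases}
\]
Both bounds are negative for large $n$. So $E(e^{B/n}L,s)<0$ for $m/2\le s<m$.

Exchanging $L$ and $L^*$ gives the same conclusion for the dual lattice $e^{-B/n}L^*$. By the symmetry of \eqref{eq:riemann}, this is the assertion for $e^{B/n}L$ and $0<s\le m/2$. Thus a suitable $B$ exists with probability at least $1-e^{-b}-o(1)$. Since $b$ was arbitrary, the theorem follows. \qed

\end{document}
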